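\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lv}{\operatorname{lv}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\sub}{\subseteq}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title{Asymptotics for Yuster's triangle packing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{triangle packing} of a graph is a set of edge-disjoint triangles, and its \emph{leave} is the set of edges it misses. \emph{Yuster's problem} (2007) is:
\begin{center}
\emph{how large must $p$ be for $G_{n,p}$ to have a packing with leave of size $O(n)$?}
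\end{center}
Yuster conjectured that $p\ge(1+\eps)\sqrt{(\log n)/n}$ is enough. The best previous bound, due to Delcourt, Kelly and Postle, was $p\ge n^{-1/3+\eps}$. We prove the conjecture and determine two sharp thresholds.

\mn
\textbf{Theorem 1.} \emph{For fixed $\eps>0$ and $(1+\eps)\sqrt{(\log n)/(2n)}\le p\le 1/2$, with high probability the smallest leave in $G_{n,p}$ has $(1/4+o(1))n$ edges.}

\mn
\textbf{Theorem 2.} \emph{For fixed $\eps>0$ and $(1+\eps)\sqrt{(3\log n)/(2n)}\le p\le 1/2$, if $G_{n,p}$ is conditioned to have even degrees and size divisible by $3$, then with high probability it has a triangle decomposition.}

\mn
The second theorem is a counterpart, for edge decompositions, of Kahn's asymptotic solution of Shamir's problem.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

A \emph{packing} of a graph $G$ is a set of edge-disjoint triangles of $G$, and its \emph{leave} is the graph of uncovered edges. Write $\lv(G)$ for the least size of a leave, and call $G$ \emph{decomposable} if $\lv(G)=0$. A decomposable graph is \emph{divisible}: its degrees are even and its size is a multiple of $3$. More generally,
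\begin{equation}\label{parity}
\lv(G)\ge \odd(G)/2,
\end{equation}
where $\odd(G)$ is the number of vertices of odd degree. The other obvious obstruction to a small leave is an edge that lies in no triangle. Our subject is whether these obstructions tell the whole story for the random graph $G_{n,p}$.

The question was raised by Yuster \cite{Yuster}. We give his conjecture as it is stated in \cite[Conjecture 1.1]{DKP}.

\begin{conj}\label{Yconj}
For fixed $\eps>0$ and $p\ge(1+\eps)\sqrt{(\log n)/n}$, w.h.p.\footnote{with high probability, that is, with probability $1-o(1)$ as $n\to\infty$} $\lv(G_{n,p})\le 3n$.
\end{conj}

The nibble \cite{Rodl,FR} gives a leave of size $o(n^2p)$ in this range, which is far from linear. Keevash \cite{Keevash} showed that w.h.p.\ $\lv(G_{n,1/2})\sim n/4$. Delcourt, Kelly and Postle \cite{DKP} obtained $\lv(G_{n,p})\le n+O(1)$ for $p\ge n^{-1/3+\eps}$, the exponent being dictated by the density of their absorbers. Recent progress has concerned \emph{fractional} decompositions. These were shown to exist for $p\ge n^{-4/11+o(1)}$ by Mahabaduge and Simkin \cite{MS}, for $p\ge n^{-1/2+o(1)}$ by Joos and Smith \cite{JoosSmith}, and for $p\ge C\sqrt{(\log n)/n}$ by Tran \cite{Tran}.

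We settle the integral problem, with the correct constants. Let $G^*_{n,p}$ be $G_{n,p}$ conditioned to be divisible.

\begin{thm}\label{ThmA}
For fixed $\eps>0$ and $(1+\eps)\sqrt{(\log n)/(2n)}\le p\le 1/2$, w.h.p.
\[
\lv(G_{n,p})=(1/4+o(1))n.
\]
\end{thm}

\begin{thm}\label{ThmB}
For fixed $\eps>0$ and $(1+\eps)\sqrt{(3\log n)/(2n)}\le p\le 1/2$, w.h.p.\ $G^*_{n,p}$ is decomposable.
\end{thm}

Since \cite{DKP} covers $p>1/2$, Theorem~\ref{ThmA} proves Conjecture~\ref{Yconj}, and shows that its constant can be lowered by a factor $\sqrt2$. Neither of our constants can be improved. The expected number of edges in no triangle is about $\frac12n^2pe^{-np^2}$, and a routine second moment calculation shows that the actual number is close to this when it is large. (Lemma~\ref{Lcoin} transfers this to $G^*_{n,p}$.) With $1-\eps$ in place of $1+\eps$, there are thus $\omega(n)$ such edges at the density of Theorem~\ref{ThmA}, and $\omega(1)$ at that of Theorem~\ref{ThmB}.

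A decomposition of $G$ is a perfect matching in the $3$-graph whose vertices are the edges of $G$ and whose edges are its triangles. Theorem~\ref{ThmB} says that, asymptotically, this $3$-graph has a perfect matching once it has no isolated vertices. For the random $r$-graph that is Shamir's problem, solved up to a constant factor by Johansson, Kahn and Vu \cite{JKV} and asymptotically by Kahn \cite{Kahn}. The basic difference here is that each new random edge is also a new constraint. So the property is not monotone, and neither those arguments nor the general threshold theorems \cite{FKNP,PP} apply.

Decomposability is, however, preserved by adding a \emph{triangle}, and our proof rests on this. Following \cite{JKV,Kahn}, we track a partition function along a random deletion process, though we delete triangles and use no entropy bounds. The gradual shrinking of an unfinished part recalls \cite{FKNP,PP}. The main estimate is a canonical paths comparison in the manner of \cite{JS,DS}. Replacing an edge by a gadget with the same divisibility properties (a ``fake edge''), and cutting a leave into bounded divisible pieces, are ideas from absorption \cite{BKLO,DP,DKP}, although we construct no absorbers.

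Section~\ref{Skeleton} proves the theorems for $np^2=\Theta(\log n)$, assuming several lemmas, and ends with an outline of the rest of the paper.

\mn
\emph{Related problems}

We do not prove a hitting time version of Theorem~\ref{ThmB}, nor Yuster's companion conjecture for random regular graphs \cite[Conjecture 1.2]{DKP}. The main lemma (Lemma~\ref{Ltask}) seems likely to extend to larger cliques, but several of the supporting constructions are particular to triangles.

\mn
\textbf{Usage}

Graphs are sets of edges on $[n]$, and $+$ denotes edge-disjoint union. The \emph{class} $\sigma(G)$ consists of the set of odd vertices and the residue of $|G|$ mod $3$. Classes form a group $\Sigma$, and adding a divisible graph does not change the class. A \emph{cherry} on a pair $uv$ is a path $uwv$, and $w$ is its \emph{centre}.

We write $\ell=\log n$ (natural logarithm). Until Section~\ref{Reduction}, $p$ always denotes a density with
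\[
d:=np^2=\Theta(\ell).
\]
A quantity is \emph{negligible} if it is at most $\ell^{-\omega(1)}$. Since this is an upper bound, we may and do take it to be $n^{-o(1)}$. A graph is \emph{sparse} if its maximum degree is a negligible multiple of $\sqrt n$, and \emph{small} if its size is a negligible multiple of $n^{3/2}$. The rate implicit in a conclusion may depend on the rates in the hypotheses. ``W.v.h.p.'' means with probability $1-O(n^{-5})$, and $a\pm b$ is a number within $b$ of $a$.

\section{Skeleton}\label{Skeleton}

In this section we prove the next statement, from which Theorems~\ref{ThmA} and \ref{ThmB} are derived in Section~\ref{Reduction}.

\begin{thm}\label{ThmC}
Fix $\eps\in(0,1/20)$, suppose $\ell/2\le d\le 40\ell$, and let $G$ be $G_{n,p}$ or $G^*_{n,p}$. There is a random variable $W\ge0$ with $\E W\le n^{3/2+o(1)}e^{-(1-11\eps)d}$ such that w.v.h.p.\ $\lv(G)\le M$, where
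\[
M=\begin{cases}0&\text{if $G$ is divisible and $W=0$,}\\
\odd(G)/2+2W+10n/\ell&\text{otherwise.}\end{cases}
\]
\end{thm}

We first state the lemmas, beginning with the one that handles the conditioning.

\begin{lemma}\label{Lcoin}
Give the pairs of $[n]$ i.i.d.\ labels. Let $Q_1,\dots,Q_k$, $k\le n$, be the sets of pairs having certain $k$ distinct labels, each of probability at least $n^{-0.9}$. Let the $Q_i'$ be independent uniform subsets of the $Q_i$. Condition on $\sigma(Q_i')=\sigma_i$ for some set of indices $i$, where $\sigma_i$ may depend on the labelling and on $Q'_{i+1},\dots,Q'_k$. This changes the law of the labelling by $n^{-\omega(1)}$ in total variation.
\end{lemma}

Say a vertex $v$ is \emph{near} an edge $f$ of $G$ if $G$ has triangles containing $f$ and $v$ respectively that share at least one edge. Let $\nu(v,x)$ be the number of edges near both $v$ and $x$, and let $\nu(X)$ be the sum of $\nu(v,x)$ over pairs from $X$. With $K$ a large constant, $G$ is \emph{generic} if:
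\begin{itemize}
\item[(G1)] degrees are at most $2np$, and each pair has at most $Kd$ cherries;
\item[(G2)] any $s\le\sqrt n\,\ell^{-5}$ neighbours of a vertex span at most $3s/2+K$ edges;
\item[(G3)] $\nu(X)\le\ell^9(p|X|+1)|X|$ for every $X\sub[n]$.
\end{itemize}
Subgraphs of generic graphs are generic.

\begin{lemma}\label{Lgen}
{\rm(a)} A binomial random subgraph, with density $p$, of any graph is generic with probability $1-O(n^{-20})$.

{\rm(b)} Let $|X|=\Theta(np)$, and choose each of the pairs in $X$, apart from a fixed negligible fraction of them, independently with probability $p$. With probability $1-n^{-\omega(1)}$ the chosen pairs contain a matching that covers all but a negligible fraction of $X$.
\end{lemma}

A \emph{host} is a graph whose complement has maximum degree a negligible multiple of $n$. A \emph{slice} is a binomial random subgraph $S$ of a host, with $np^2=\Theta(\ell)$. The \emph{removal process} $S(t)$ starts at $S(0)=S$ and deletes (the edges of) each triangle that is present at rate $1/d$. We run it only for a short time, measured in units of
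\[
\tau=(\log\ell)^{-5}.
\]

Given a graph $A$, and distinct vertices $w_e,x_e,y_e\notin V(A)$ for the edges $e=uv$ of $A$, set
\[
A'=\bigcup_e uw_ev,\qquad A''=\bigcup_e ux_ew_ey_ev
\]
(unions of paths). Both $A+A'$ and $A'+A''$ are decomposable.

A \emph{task system} on a host $\Gamma$ has parameters $b=O(1)$, $\eta\in[1/n,1]$ and $D\le n$. It consists of a finite set of \emph{tasks} and, for each $H\sub\Gamma$, a family $\cV(H)$ of sets of tasks, called the \emph{states valid for $H$}. Each task $Y$ has a random \emph{option} $A_Y$, which is a nonempty divisible graph with at most $b$ edges. We require the following.
\begin{itemize}
\item[(T1)] If $Z$ is a valid state, then the union $U(Z)$ of all possible options of its tasks has maximum degree at most $D$, and $\sum_{Y\in Z}\pr(e\in A_Y)\le\eta$ for every pair $e$.
\item[(T2)] $\cV(H)\sub\cV(H+T)$ for every triangle $T\sub\Gamma-H$.
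\item[(T3)] If $A$ is an option of $Y\in Z$, $A'+A''\sub\Gamma-H$ and $Z\in\cV(H+A'')$, then $Z-Y\in\cV(H+A'+A'')$.
\end{itemize}
Let $\psi(H)$ be the least size of a state valid for $H$ (or $\infty$ if there is none). The next lemma is the main point of the paper.

\begin{lemma}\label{Ltask}
Let $S$ be a slice on the host of a task system. Suppose that, with probability $1-O(n^{-10})$, at most $m$ tasks belong to states valid for $S$. Let $1\le j\le j_0\le n^2$, put
\[
\Lambda=4\log(m/j),\qquad\kappa=\eta\Big(\frac1d+\frac{D}{np}\Big),
\]
and assume $\Lambda\to\infty$, $j\Lambda/\ell\to\infty$ and
\begin{equation}\label{rate}
\kappa\Lambda\log(8j_0/j)=o(\tau).
\end{equation}
Then for $t_0\in\{0,\tau\}$,
\[
\pr\big(\psi(S(t_0))\ge j\big)\le\pr\big(\psi(S(t_0+\tau))>j_0\big)+O(n^{-5}).
\]
\end{lemma}

It is used twice, the first time to prove:

\begin{lemma}\label{Lsmall}
If $S$ is a slice, then w.v.h.p.\ $S(\tau)$, and hence also $S$, has a packing with small leave.
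\end{lemma}

The remaining lemmas prepare for the second use.

\begin{lemma}\label{Lrepair}
Let $G$ be generic and have a packing with small leave. Suppose each neighbourhood in $G$ contains a matching that misses only a negligible multiple of $\sqrt n$ of its vertices. Then $G$ has a packing with sparse leave.
\end{lemma}

A \emph{marked packing} is a packing in which one edge of each triangle has been chosen and directed; we call it the \emph{arc} of the triangle. A cherry $uwv$ is \emph{marked} if $u\to w$ and $v\to w$ are arcs. If the corresponding triangles are $uwx$ and $vwy$, the cherry \emph{releases} the path $uxwyv$. Thus an edge $uv$ outside the packing, together with these two triangles, can be repartitioned into the triangle $uwv$ and the released path. A pair is \emph{good} for a marked packing of a slice if it has at least $d/300$ marked cherries.

\begin{lemma}\label{Lreserve}
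W.v.h.p.\ a slice has a marked packing with sparse leave whose good pairs form a host.
\end{lemma}

\begin{lemma}\label{Lfan}
There is a constant $K'$ for which the following holds. Let $G$ be generic, $\cP$ a packing of $G$, and $R\sub G$ sparse. For each $e\in R$ we can \emph{keep} all but at most $K'$ of its cherries in $G$, so that:

{\rm(a)} for each ordered pair $(u,w)$, at most one kept cherry has an end at $u$ and centre $w$;

{\rm(b)} the kept cherries, together with the triangles of $\cP$ that share edges with them, form a sparse graph.
\end{lemma}

A \emph{connector} from $a$ to $b$ (possibly $a=b$) is a set of four distinct triangles of a marked packing with arcs $a\to w\leftarrow y\to w'\leftarrow b$. Each triangle splits into its arc and a two-edge path with the same ends. So a connector can be split into two $a$--$b$ trails, the first having any prescribed length in $\{4,\dots,8\}$, and in particular any prescribed length mod $3$.

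\begin{lemma}\label{Lconn}
Let $\cP$ be a marked packing of a generic graph, with good pairs forming a host. Suppose we are given a set of triangles of $\cP$ with sparse union, and a list of pairs $(a,b)$ in which each vertex occurs a negligible multiple of $\sqrt n$ times. Then the pairs have connectors with sparse union that share no triangles with each other or with the given set.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
We discard events of probability $O(n^{-5})$ as they arise.

\mn
\emph{Slices.} Label the pairs independently. A pair is a \emph{coin} with probability $n^{-0.9}$, has label $4$ with probability $(1-5\eps)p-n^{-0.9}/2$, has each of the labels $1,2,3,5,6$ with probability $\eps p$, and is otherwise blank. Let $G^+$ be the graph of nonblank pairs, which is generic, and $Q$ the set of coins. Then $G_{n,p}=(G^+-Q)+Q'$, with $Q'$ a uniform subset of $Q$. By Lemma~\ref{Lcoin}, up to negligible total variation error $n^{-\omega(1)}$, we obtain $G^*_{n,p}$ by instead taking $Q'$ uniform among the subsets that make this graph divisible. In either case we may, given $Q$, sample in advance a set $Q_\sigma\sub Q$ for every class $\sigma$, and then put $Q'=Q_{\sigma(G^+-Q)}$.

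Expose $Q$ and let $\Gamma_1$ be its complement. For $i=1,2,3$ in turn, expose the pairs with label $i$, and let $S_i$ consist of those in $\Gamma_i$. This is a slice, so it has a marked packing $\cP_i$ as in Lemma~\ref{Lreserve}. Let $\Gamma_{i+1}$ be the set of pairs in $\Gamma_i-S_i$ that are good for $\cP_i$; this is again a host. For $i=4,5,6$ let $S_i$ be the set of pairs in $\Gamma_4$ with label $i$. Each of these three is a slice, conditionally on the other two and on everything else.

Let $R$ be the set of edges of $G^+$ that are neither covered by $\cP_1,\cP_2,\cP_3$ nor in $S_4,S_5,S_6$. It consists of the coins, three sparse leaves, and labelled pairs lying outside the relevant hosts, so it is sparse by the Chernoff bound. Call an edge of $R$ \emph{low} if it has fewer than $K'+4$ cherries in $S_4$, and let $W$ be the number of low edges (or $0$ if one of the preceding steps has failed). We may expose $R$ before $S_4$. Each edge of $R$ then has a binomial number of cherries in $S_4$, with mean at least $(1-11\eps)d$. This gives the bound on $\E W$.

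\mn
\emph{Tasks.} Condition on everything except $S_5$, which is then a slice on $\Gamma=\Gamma_4-S_4-S_6$. For $H\sub\Gamma$, let $\widehat H$ be the graph we get instead of $G$ when $S_5$ is replaced by $H$ (and $Q'$ is chosen by the rule above). Let $M(H)$ be the corresponding value of $M$. Adding a divisible graph to $H$ adds the same graph to $\widehat H$ and does not change $M(H)$.

A \emph{fan} on a good pair consists of all but at most $K'$ of its marked cherries. A task $Y$ consists of:
\begin{itemize}
\item a nonempty divisible graph $Y_0$ with at most $18$ edges, all good for $\cP_2$;
\item a fan in $\cP_2$ on each edge of $Y_0$;
\item a fan in $\cP_1$ on each edge released by a cherry of the preceding fans.
\end{itemize}
All the triangles involved must be distinct and edge-disjoint from $Y_0$. Write $Y^*$ for the union of $Y_0$ and these triangles. To obtain $A_Y$, replace each edge of $Y_0$ by the path released by a uniformly chosen cherry of its fan, and then do the same for each edge of these paths. Then $A_Y$ is divisible, $|A_Y|=16|Y_0|$, and
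\begin{equation}\label{option}
Y^*-A_Y\text{ is decomposable.}
\end{equation}
Each edge lies in $A_Y$ with probability $O(\ell^{-2})$.

Declare $Z$ valid for $H$ if the graphs $Y^*$, $Y\in Z$, are edge-disjoint subgraphs of $\widehat H$, their union has maximum degree at most $D:=\sqrt n/\ell$, and
\[
\lv\Big(\widehat H-\sum_{Y\in Z}Y^*\Big)\le M(H).
\]
Then (T1) holds with $\eta=O(\ell^{-2})$, and (T2) is clear. Property (T3) holds because $Y^*+A'=(Y^*-A)+(A+A')$ is decomposable, by \eqref{option}.

A task involves $O(\ell)$ fans. By (G1) for $S_1$ and $S_2$, each fan can be chosen in $\ell^{O(1)}$ ways. So there are at most $m=\exp[C\ell\log\ell]$ tasks, for a suitable constant $C$. Take $j=1$ and $j_0=n^2$. Then $\kappa=O(\ell^{-3})$, and the left side of \eqref{rate} is $O(\log\ell/\ell)$. If $\psi(S_5)=0$ then $\lv(G)\le M$. Thus, applying Lemma~\ref{Ltask} with $t_0=0$ and averaging over the conditioning, we need only show that
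\begin{equation}\label{start}
\text{w.v.h.p.\ some state is valid for $S_5(\tau)$.}
\end{equation}

\mn
\emph{Proof of \eqref{start}.} We partition the graph $\widehat{S_5(\tau)}$, which has the same class as $G$, into triangles, tasks and a leave. Its low edges go into the leave.

Apply Lemma~\ref{Lfan} to $R\sub G^+$, with the empty packing. Each edge of $R$ that is not low keeps at least four cherries in $S_4$, and by (a) each kept cherry shares edges with at most two others. By Haxell's theorem (Section~\ref{Conc}) these edges of $R$ have edge-disjoint cherries in $S_4$. The union $B$ of these cherries is sparse, by (b). Use them to cover the edges of $R$ that are present and not low. The cherries of absent coins are put aside for now.

Let $F$ be a maximal matching in $S_4-B$ among the odd vertices of the graph $G$ minus its low edges, and put $F$ in the leave. Then $|F|\le\odd(G)/2+W$. By the Chernoff bound, any $n/\ell$ vertices span at least $n^2p/(4\ell^2)$ edges of $S_4$, which is more than they span in $B$. So fewer than $n/\ell$ of these odd vertices are unmatched.

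Next consider
\[
G'=(S_4-B-F)+S_5(\tau)+S_6.
\]
By Lemma~\ref{Lsmall} each of $S_4$, $S_5(\tau)$, $S_6$ has a packing with small leave. Since $B+F$ is sparse, so has $G'$. Fix $v$ and let $X$ be its neighbourhood in $S_4+S_5(\tau)+S_6$. By the Chernoff bound and (G1), $|X|=\Theta(np)$ and all but a negligible fraction of the pairs in $X$ lie in $\Gamma_4-S_4-S_5$. The edges of $S_6$ inside $X$ are independent of the choice of $X$. So Lemma~\ref{Lgen}(b) gives a matching of $S_6$ covering all but a negligible fraction of $X$, and removing $B+F$ affects only a negligible fraction of $X$. By Lemma~\ref{Lrepair}, $G'$ has a packing with sparse leave. Let $L$ be this leave together with the cherries put aside. Apart from the $\cP_i$, only $L$ remains to be dealt with.

We now make three applications of Lemma~\ref{Lconn} to $\cP_3$, each avoiding the triangles already used. The first makes $L$ divisible, and is skipped if $G$ is divisible and $W=0$, since then $L$ is divisible already. Pair the odd vertices of $L$, join each pair by a connector, and take one more connector from some vertex to itself. For each connector add one trail to $L$ and the other to the leave, choosing lengths so that $3$ divides $|L|$. The leave now has at most $M$ edges, and we add no more to it. If $L$ is empty we are done.

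In the second application, order the components of $L$, join consecutive ones by connectors, and add these to $L$. Now $L$ has an Euler tour $v_0v_1\dots v_k$, with $3\mid k$.

In the third, take a connector $C_i$ from $v_i$ to $v_{k-i}$ for each $1\le i<k/2$. Form the $i$th \emph{piece} from the edges $v_{i-1}v_i$ and $v_{k-i}v_{k-i+1}$, the first trail of $C_i$, and (for $i>1$) the second trail of $C_{i-1}$. The one or two remaining edges of the tour and the second trail of the last connector form a final piece. All pieces have even degrees and at most $18$ edges. Split the $C_i$ in turn so that each piece has size divisible by $3$; for the final piece this is then automatic.

The union of the pieces is sparse and lies in $\Gamma_3$, so its edges are good for $\cP_2$. Apply Lemma~\ref{Lfan} to it, with $G^+$ and $\cP_2$, and take the kept marked cherries as fans. By (a), no triangle is used twice. By (b), the released edges form a sparse graph. They lie in $\Gamma_2$, so they are good for $\cP_1$, and a second application gives them fans in $\cP_1$. Each piece has now become a task, and the union of these tasks is sparse. The unused triangles of the $\cP_i$ join the packing, and we have a valid state.
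\end{proof}

\noindent
\emph{Orientation.} Read backwards, the removal process adds random triangles, and this can only create valid states. Lemma~\ref{Ltask} says that it makes the number of tasks decay exponentially, at rate about $1/(\kappa\Lambda)$. If the decay were slower, adding a triangle would hardly change a natural distribution on valid states. Then neither would adding $A''$ or $A'+A''$, since each can be built by adding and deleting triangles. But by (T3) these additions dispose of a task.

An edge acquires new triangles at rate only about $d$. So for tasks with a single option the decay is too slow to finish in the time available, though it suffices for Lemma~\ref{Lsmall}. The fans overcome this. They reduce $\eta$ by a factor $\ell^2$, while increasing $\Lambda$ by a factor of only $\log\ell$, because a fan is nearly determined by the pair on which it sits. This is what allows $S_5$ to be an arbitrarily small part of the graph, and so gives the sharp constants.

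\mn
\emph{Outline.} Section~\ref{Conc} lists the standard results we use. The deterministic Lemmas~\ref{Lrepair}, \ref{Lfan} and \ref{Lconn} are proved in Section~\ref{Det}. Section~\ref{Slices} derives Lemmas~\ref{Lsmall} and \ref{Lreserve}, and Section~\ref{Main} proves Lemma~\ref{Ltask}. Section~\ref{Reduction} proves Lemma~\ref{Lcoin} and completes the proofs of the main theorems. Lemma~\ref{Lgen} and a routine nibble are left to the appendix.

\section{Concentration and other tools}\label{Conc}

We use the Chernoff bounds and two forms of the bounded differences inequality \cite{McD}. If $f$ is a function of independent variables, and changing the $i$th changes $f$ by at most $c_i$, then
\begin{equation}\label{BD1}
\textstyle\pr(|f-\E f|>y)\le2\exp[-2y^2/\sum c_i^2].
\end{equation}
If the variables are indicators whose expectations sum to at most $\mu$, and every $c_i$ is at most $c$, then
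\begin{equation}\label{BD2}
\pr(|f-\E f|>y)\le2\exp[-y^2/(2c^2\mu+cy)].
\end{equation}
We also use the adapted form of the Chernoff bound: if $X_i\in[0,c]$ and $\sum\E[X_i\mid X_1,\dots,X_{i-1}]\le\mu$ always, then $\pr(\sum X_i>2\mu)\le e^{-\mu/(3c)}$.

By the Chernoff bound, w.v.h.p.\ a slice $S$ on $\Gamma$ satisfies, for all $u$ and $v$,
\begin{equation}\label{nbhd}
|N_S(u)|=(1\pm1/\ell)np\quad\text{and}\quad|N_S(u)\setminus N_\Gamma(v)|/(np)\text{ is negligible.}
\end{equation}

Haxell's theorem \cite{Haxell} says that if the vertices of a graph of maximum degree $\Delta$ are partitioned into sets of size at least $2\Delta$, then some independent set meets all of them. Finally, we need the simplest case of the theorem of Graver and Jurkat \cite{GJ} and Wilson \cite{Wilson}.

\begin{thm}\label{GJW}
An integer weighting of the pairs from a set of at least five vertices, with all weighted degrees even and total weight divisible by $3$, is an integer combination of triangles on that set.
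\end{thm}

\section{Proofs of Lemmas~\ref{Lrepair}, \ref{Lfan} and \ref{Lconn}}\label{Det}

\begin{proof}[Proof of Lemma~\ref{Lrepair}]
Choose a negligible $\gamma$ such that the given packing $\mathcal M$ has a leave of size at most $\gamma^3n^{3/2}$, and each of the given matchings misses at most $D:=\gamma\sqrt n$ vertices. The matching in $N(v)$ gives a \emph{star} of edge-disjoint triangles through $v$, covering all but $D$ of the edges at $v$.

Let $X_0$ be the set of vertices with degree greater than $D$ in the leave, so $|X_0|\le2\gamma^2n$. By (G3),
\begin{equation}\label{nuX}
\nu(X)\le D|X|/4\quad\text{whenever }|X|\le4\gamma^2n.
\end{equation}
Starting from $X=X_0$, add to $X$ any $x$ with $\sum_{v\in X}\nu(v,x)>D$, for as long as possible. We add fewer than $|X_0|$ vertices (if any), since at that point we would have $\nu(X)>D|X|/2$. By \eqref{nuX} applied to the subsets of $X$, we can order $X$ so that $\sum_{v'<v}\nu(v',v)\le D$ for each $v\in X$.

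Go through $X$ in this order, selecting each triangle in the star of $v$ that is edge-disjoint from those already selected. An edge common to the stars of $v$ and $v'$ is near both, so at most $D$ triangles are rejected at $v$. Then add the triangles of $\mathcal M$ that are edge-disjoint from the selected ones.

At most $3D$ edges are now uncovered at any $v\in X$. A newly uncovered edge at $x\notin X$ is in a triangle of $\mathcal M$ that shares an edge with the star of some $v\in X$, so it is near both $v$ and $x$. Hence at most $2D$ edges are uncovered at $x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lfan}]
We obtain (a) and (b) separately, each at the cost of $O(1)$ cherries per edge of $R$.

For (a), fix $u$ and a nonempty $X\sub N_R(u)$. Let $X'$ be the set of vertices in $N_G(u)\setminus X$ with at least two neighbours in $X$. By (G1), $|X\cup X'|\le(Kd+1)|X|$, so (G2) applies and gives
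\[
2|X'|\le e(X\cup X')\le\tfrac32(|X|+|X'|)+K.
\]
Thus $|X'|\le3|X|+2K$ and $e(X\cup X')\le6|X|+4K$, so some $v\in X$ has $O(1)$ neighbours in $X\cup X'$. Assign to $uv$ the other common neighbours of $u$ and $v$. None of them is adjacent to another member of $X$. Start from $X=N_R(u)$, and repeatedly make such an assignment and delete $v$ from $X$. Then each centre is assigned at most once at $u$. We keep a cherry only if its centre is assigned to it at both ends.

For (b), the \emph{outer} vertices of a cherry on $uv$ are its centre and the vertices, other than $u$ and $v$, of the triangles of $\cP$ containing its edges. They are all near $uv$. A given $x$ is outer for at most three cherries on $uv$: it can be the centre, or lie in the triangle of $\cP$ containing $ux$, or in the one containing $vx$.

Take a negligible $\gamma$ with $\Delta(R)\le\gamma^4\sqrt n$. For nonempty $R'\sub R$, let $X$ be the set of vertices that are outer for at least $\gamma\sqrt n$ cherries on edges of $R'$. Then
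\[
|X|\le3Kd|R'|/(\gamma\sqrt n)=O(d\gamma^3n),
\]
and (G3) gives $\nu(X)<|R'|$. So some $e\in R'$ is near at most one vertex of $X$. Discard the at most three cherries on $e$ for which this vertex is outer. Start from $R'=R$, and repeatedly do this and delete $e$ from $R'$.

A cherry with outer vertex $x$ survives only if its edge is treated when $x\notin X$. At the first such time, fewer than $\gamma\sqrt n$ cherries on edges of $R'$ have $x$ as an outer vertex. So $x$ is outer for fewer than $\gamma\sqrt n$ kept cherries, and it is an end of $O(d\gamma^4\sqrt n)$. This gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lconn}]
Let $D$, a negligible multiple of $\sqrt n$, bound both the degrees in the given union and the number of occurrences of a vertex in the list. Each pair $(a,b)$ has $\Omega(nd^2)$ connectors, since almost every $y$ forms good pairs with both $a$ and $b$. Go through the list, each time choosing uniformly among the connectors with no triangle that is given or already used. Stop if the union of these triangles has a degree exceeding $CD$, where $C$ is a large constant.

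Until we stop, (G1) shows that $O(CD\cdot np\cdot d)=o(nd^2)$ connectors for $(a,b)$ are unavailable. So each connector is chosen with conditional probability $O(1/(nd^2))$, with a constant not depending on $C$.

Fix an arc $f$. It is the first arc of $O(npd)$ connectors for $(a,b)$, and only if $a$ is its tail. It is the second arc of $O(d)$ of them, and only if $a$ is adjacent to its head. The other two positions are symmetric. Summing over the list, the conditional probabilities that $f$ is used total $O(Dnpd/(nd^2))=O(D/(np))$. Each vertex lies in at most $np$ triangles of $\cP$, so its conditional expected gains in degree total $O(D)$. By the adapted Chernoff bound, w.h.p.\ we never stop.
\end{proof}

\section{Proofs of Lemmas~\ref{Lsmall} and \ref{Lreserve}}\label{Slices}

The starting point is the following output of the nibble, proved in the appendix.

\begin{lemma}\label{Lnibble}
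If $S$ is a slice, then w.v.h.p.\ $S(2\tau)$ has a packing whose leave is the union of a graph of maximum degree $O(\tau^2np)$ and a set of at most $n^{3/2}\exp[-\ell^{1/4}]$ edges.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lsmall}]
Let $\gamma=\exp[-(\log\ell)^2]$ and $j=\gamma n^{3/2}$. Suppose $S$ satisfies (G1). Then it has $O(n^3\ell^3)$ six-cycles, and only $n^{5/2+o(1)}$ closed walks of length six that are not cycles. A subgraph with at least $j$ edges has largest eigenvalue at least $2j/n$. So it has at least $(2j/n)^6$ closed walks of length six, and hence $\Omega(\gamma^6n^3)$ six-cycles.

Let $\mathcal C$ contain each six-cycle of $K_n$ independently with probability $\gamma^{-7}n^{-3/2}$. A given subgraph as above contains no member of $\mathcal C$ with probability $\exp[-\Omega(n^{3/2}/\gamma)]$, while $S$ has at most $2^{n^2p}$ subgraphs. By averaging, we can fix $\mathcal C$ so that, with probability $1-O(n^{-10})$,
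\begin{itemize}
\item $S$ contains at most $m:=\gamma^{-8}n^{3/2}$ members of $\mathcal C$, and
\item every subgraph of $S$ with at least $j$ edges contains a member of $\mathcal C$.
\end{itemize}

The tasks are the members of $\mathcal C$, each being its own unique option. Let $D=O(\tau^2np)$ be the degree bound in Lemma~\ref{Lnibble}. A state is valid for $H$ if its cycles are edge-disjoint subgraphs of $H$, their union $U$ has maximum degree at most $D$, and $\lv(H-U)\le2j$. Then (T1)--(T3) hold with $\eta=1$.

Take the packing of Lemma~\ref{Lnibble}, and greedily remove members of $\mathcal C$ from the first part of its leave until fewer than $j$ edges remain there. This shows that w.v.h.p.\ $\psi(S(2\tau))\le j_0:=n^2p$. Here $\kappa=O(\tau^2)$, and both $\Lambda$ and $\log(8j_0/j)$ are $\Theta((\log\ell)^2)$, so \eqref{rate} holds. By Lemma~\ref{Ltask} with $t_0=\tau$, w.v.h.p.\ $\psi(S(\tau))<j$, and then $\lv(S(\tau))\le8j$.
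\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lreserve}]
By \eqref{nbhd} and Lemma~\ref{Lgen}, w.v.h.p.\ the slice $S$ is generic and has the matchings required in Lemma~\ref{Lrepair}. With Lemma~\ref{Lsmall}, this gives a packing $\cP$ with sparse leave.

Fix $u$ and expose $N_S(u)$. For $v\notin N_S(u)\cup\{u\}$, the numbers of cherries on $uv$ are independent binomials, with means at least $0.8d$ by \eqref{nbhd}. So w.v.h.p., for every $u$, all but a negligible fraction of the vertices $v$ have at least $d/2$ cherries on $uv$. The number of two-edge paths from $u$ that meet the leave is a negligible multiple of $n$. So the same statement holds for cherries whose edges are covered by $\cP$.

Now mark each triangle independently, in one of the six possible ways. For $v$ as above, at least $d/7$ of the cherries on $uv$ use disjoint pairs of triangles. Each of these is marked with probability $1/36$, independently, so $uv$ is good with probability $1-e^{-\Omega(\ell)}$. Consider the number of $v$ for which $uv$ is not good. The mark of a triangle containing $u$ changes it by $O(np)$. The mark of any other triangle changes it by at most $2$, and only $O((np)^2)$ such triangles matter. By \eqref{BD1}, with positive probability this number is a negligible multiple of $n$ for every $u$.
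\end{proof}

\section{Proof of Lemma~\ref{Ltask}}\label{Main}

Set $\lambda=e^{-\Lambda}=(j/m)^4$ and
\[
\Phi(H)=\sum_{Z\in\cV(H)}\lambda^{|Z|}.
\]
For a parameter $a$, with $z=e^{-a}$, define
\[
\theta(H)=\frac z{z+\Phi(H)},\qquad
h(H,Z)=\frac{z\,\lambda^{|Z|}}{(z+\Phi(H))^2}\,\mathbf 1_{\{Z\in\cV(H)\}}.
\]
Thus $\theta$ is a smoothed indicator of the event $\Phi<e^{-a}$, and
\[
\sum_Zh(H,Z)=\theta(H)(1-\theta(H))=-\frac{\partial}{\partial a}\theta(H).
\]
By (T2), $\Phi':=\Phi(H+T)\ge\Phi:=\Phi(H)$ for a triangle $T$. In passing from $H$ to $H+T$, the new states receive total mass $z(\Phi'-\Phi)/(z+\Phi')^2$, and the old ones lose $z\Phi[(z+\Phi)^{-2}-(z+\Phi')^{-2}]$. Comparing these with
\[
\theta(H)-\theta(H+T)=\frac{z(\Phi'-\Phi)}{(z+\Phi)(z+\Phi')}
\]
gives
\begin{equation}\label{smooth}
\sum_Z|h(H+T,Z)-h(H,Z)|\le3\,[\theta(H)-\theta(H+T)].
\end{equation}

For fixed $a$, the derivative of $\E\theta(S(t))$ with respect to $t$ is
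\[
\cF=\frac1d\,\E\sum_{T\sub S(t)}[\theta(S(t)-T)-\theta(S(t))].
\]
Write $V=\E[\theta(S(t))(1-\theta(S(t)))]$. We will show that, uniformly in $a$ and $t\le2\tau$,
\begin{equation}\label{key}
\E\sum_Zh(S(t),Z)\,|Z|\le O(\kappa)\,\cF+O(\lambda m)\,V+O(n^{-8}).
\end{equation}

We first check that this gives the lemma. Let
\[
a=a(t)=(j\Lambda/4)(8j_0/j)^{(t-t_0)/\tau}\qquad(t_0\le t\le t_0+\tau),
\]
and note that $e^{-a/2}=n^{-\omega(1)}$. If some valid state has $|Z|\le a/(2\Lambda)$, then $\Phi\ge e^{-a/2}$ and so $\theta\le e^{-a/2}$. Hence the left side of \eqref{key} is at least $(a/(2\Lambda))(V-e^{-a/2})$. Also $\lambda m=o(j)=o(a/\Lambda)$ and $1/\kappa\le nd$. So \eqref{key} implies
\[
\cF\ge\Omega\big(a/(\kappa\Lambda)\big)V-O(n^{-6}).
\]
By \eqref{rate}, $a'(t)=o(a/(\kappa\Lambda))$. Therefore, with $a$ now varying,
\begin{equation}\label{mono}
\frac{\mathrm d}{\mathrm dt}\E\theta(S(t))=\cF-a'(t)V\ge-O(n^{-6}).
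\end{equation}

At time $t_0+\tau$ we have $a=2j_0\Lambda$, so $\psi\le j_0$ implies $\theta\le e^{-a/2}$. At time $t_0$, suppose that $\psi\ge j$ and that at most $m$ tasks belong to valid states. (By (T2), the latter holds for $S(t)$ whenever it holds for $S$.) Then
\[
\Phi\le\lambda^{j/2}(1+\lambda^{1/2})^m\le\exp[-j\Lambda/2+j]=z\,n^{-\omega(1)},
\]
so $\theta=1-n^{-\omega(1)}$. Integrating \eqref{mono} now proves the lemma.

\begin{proof}[Proof of \eqref{key}]
Let $\pi$ be the law of $S(t)$. We first show that for $J\sub\Gamma-H$ with $|J|=O(1)$,
\begin{equation}\label{ratio}
\pr\big(S(t)=H,\ S\text{ satisfies (G1)},\ S\cap J=\emptyset\big)=O(p^{-|J|})\,\pi(H+J).
\end{equation}
A trajectory in which $k$ specified triangles are deleted at specified times has density
\[
\pr(S)\,d^{-k}\exp\Big[-\frac1d\int_0^t\#\{\text{triangles of }S(s)\}\,\mathrm ds\Big].
\]
Take a trajectory in the event in \eqref{ratio}, and add $J$ to the graph at all times. This is an injective map to trajectories ending at $H+J$. It multiplies $\pr(S)$ by at least $p^{|J|}$ and, by (G1), adds only $O(d)$ triangles at any time. This proves \eqref{ratio}.

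\mn
\emph{Two paths.} For each isomorphism type of option $A$, we fix two sequences of graphs on a bounded set of labels, which includes the \emph{roots} $V(A)$. Both start at the empty graph, and each step adds or deletes a triangle. No edge joins two roots.

The \emph{short path} ends at $A'+A''$. For each edge $e=uv$ of $A$ in turn, it adds $uw_ex_e$ and then $vw_ey_e$.

The \emph{long path} ends at $A''$. The graph $A'$ is divisible. At each root $u$, pair up the edges of $A'$, and for each pair $uw,uw'$ subtract the triangle $uww'$. What remains is a weighting of pairs of non-roots, to which Theorem~\ref{GJW} applies (after adding a few labels if necessary). So there is an identity of multigraphs
\begin{equation}\label{multi}
A'+\sum T^-=\sum T^+,
\end{equation}
in which each of the boundedly many triangles $T^\pm$ contains at most one root. Call the labels used so far \emph{basic}. Give each edge $f$ of the multigraph \eqref{multi}, counting copies separately, a cherry $g_f$ with a new centre of its own. For the edges of $A'$ use the centres $x_e,y_e$, so that their cherries form $A''$.

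For each $T^+$ in turn, add the three triangles $f+g_f$, $f\in T^+$, and then delete $T^+$. This produces all the cherries $g_f$. Then, for each $T^-$ in turn, add $T^-$ and delete the three triangles $f+g_f$, $f\in T^-$. What is left is $A''$. Every graph along the way is simple: it consists of some cherries $g_f$ and some edges of the single triangle $T^\pm$ being treated.

\mn
\emph{Using the paths.} Fix a state $Z$ and $Y\in Z$, and write $U=U(Z)$ and $H=S(t)$. Sample $A=A_Y$. Let $\varphi$ fix the roots and send the other labels independently and uniformly to $[n]$. Call the outcome \emph{admissible} if $S$ satisfies (G1), $\varphi$ is injective, every edge used on either path is mapped into $\Gamma-S$, and
\begin{equation}\label{light}
|N_U(v)\cap N_H(\varphi(w_e))|\le8b(1+Dp)\quad\text{for each }e=uv\in A
\end{equation}
(with $u,v$ ordered as in the short path). Given (G1), the left side of \eqref{light} has mean at most $D\cdot2np/n=2Dp$. So by Markov's inequality, given the process and $A$, the outcome is admissible with probability at least $1/2$ whenever (G1) holds.

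In an admissible outcome, the paths lead from $H$ to $H_1=H+\varphi(A'+A'')$ and to $H_2=H+\varphi(A'')$. Let $\Delta$ be the sum, over all steps of both paths, of the absolute change in $h(\cdot,Z)$. If $Z\notin\cV(H_2)$ then $h(H,Z)\le\Delta$. Otherwise $Z-Y\in\cV(H_1)$ by (T3). In either case,
\begin{equation}\label{pointwise}
h(H,Z)\le\Delta+h(H_1,Z)\,\mathbf 1_{\{Z-Y\in\cV(H_1)\}}.
\end{equation}
We take expectations over admissible outcomes, and sum over $Z$ and $Y\in Z$. By (T1),
\begin{equation}\label{load}
\sum_{Y\in Z}\pr(v\in V(A_Y))\le\eta D\ \text{ for each $v$,}\qquad\text{and so }|Z|\le\eta Dn\le n^2.
\end{equation}
Thus the left side of \eqref{pointwise} contributes at least half the left side of \eqref{key}, less $O(n^{-18})$. It remains to bound the two terms on the right. In both cases we use \eqref{ratio} to pass from $H$ to a graph $H'=H+\varphi(J)$ with law $\pi$. Any such $H'$ has degrees $O(np)$ and $O(d)$ cherries on each pair.

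\mn
\emph{The second term.} Take $J=A'+A''$. Given $H'$ and $A$,
\[
p^{-|J|}\,\pr(\varphi(J)\sub H')\le\big(O(d)\,n^{-1}p^{-2}\big)^{3|A|}=O(1).
\]
So this term contributes at most a constant times
\[
\sum_{H'}\pi(H')\sum_Z\sum_{Y\in Z}h(H',Z)\,\mathbf 1_{\{Z-Y\in\cV(H')\}}.
\]
In each nonzero summand, $h(H',Z)=\lambda h(H',Z-Y)$. If at most $m$ tasks belong to states valid for $H'$, the inner double sum is therefore at most $\lambda m\,\theta(H')(1-\theta(H'))$. It is always at most $n^2$. So the total is $O(\lambda m)V+O(n^{-8})$.

\mn
\emph{The first term.} There are $O(1)$ types and steps, so fix one of each. Let the step be between $J-T_0$ and $J$, in either direction. By \eqref{ratio}, it contributes at most a constant times
\begin{equation}\label{step}
\sum_{H'}\pi(H')\sum_{T\sub H'}\sum_Z|h(H',Z)-h(H'-T,Z)|\;c(H',T,Z).
\end{equation}
Here $c(H',T,Z)$ is $p^{-|J|}$ times the sum over $Y\in Z$ of the probability that $A_Y$ has the given type, $\varphi$ is injective, $\varphi(J)\sub H'$, $\varphi(T_0)=T$, and \eqref{light} holds for $H'-\varphi(J)$. We claim that
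\begin{equation}\label{cong}
c(H',T,Z)=O(\kappa/d).
\end{equation}
Given this, \eqref{smooth} bounds \eqref{step} by $O(\kappa)\cF$, and \eqref{key} follows.

For \eqref{cong} we place the labels successively, starting with the $O(1)$ ways to place $T_0$ on $T$. Each non-root label carries a factor $n^{-1}$ and each edge of $J$ a factor $p^{-1}$. An unconstrained label thus contributes $1$. The centre of a cherry in $J$ whose ends are already placed contributes $O(d)n^{-1}p^{-2}=O(1)$, or just $n^{-1}p^{-2}=1/d$ if its position is prescribed.

On the long path, let $T_1$ be the triangle $T^\pm$ being treated, and $i\in\{1,2,3\}$ the number of its edges in $J$. Each placement of $T_1$ has weight $O(\eta Dn^{-2})$, after summing over the tasks and options consistent with it. This follows from the first part of \eqref{load} if $T_1$ contains a root, and from the second if it does not. The remaining basic labels are then unconstrained, and the remaining cherries contribute $O(1)$. If $T_0=T_1$, the total is
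\[
O(\eta Dn^{-2}p^{-3})=O\big(\eta D/(np\,d)\big).
\]
Otherwise $T_0=f+g_f$ with $f\in T_1$. Then $T_1$ has $O(np^{i-1})$ placements and the centre of $g_f$ is prescribed. The total is
\[
O\big(np^{i-1}\cdot\eta Dn^{-2}\cdot p^{-i}/d\big)=O\big(\eta D/(np\,d)\big).
\]

On the short path, the edges of $A$ other than the current edge $e=uv$ contribute $O(1)$ once $A$ is given. If $T_0=uw_ex_e$, the total is again $O(\eta Dn^{-2}p^{-3})$. If $T_0=vw_ey_e$, then $v$ and $w_e$ are placed, and $u$ must lie in $N_U(v)\cap N_{H'}(w_e)$. By \eqref{light}, either this set has size $O(1+Dp)$ or there is no contribution. By (T1), the options containing $uv$ have total weight at most $\eta$. There are $O(d)$ positions for $x_e$. The total is
\[
O\big((1+Dp)\,\eta\,d\,n^{-3}p^{-6}\big)=O\big(\eta(1+Dp)/d^2\big)=O(\kappa/d).
\]
This proves \eqref{cong}.
\end{proof}

\section{Reduction}\label{Reduction}

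We now drop the assumption that $d=\Theta(\ell)$.

\begin{proof}[Proof of Lemma~\ref{Lcoin}]
A character of $\Sigma$ takes a pair $e$ to $\chi(e)=(-1)^{|e\cap X|}\zeta$, where $|X|\le n/2$ and $\zeta^3=1$. Let $\|\chi\|$ be the number of pairs with $\chi(e)\ne1$. This is $|X|(n-|X|)$ if $\zeta=1$, and $\binom n2$ otherwise. So
\begin{equation}\label{chars}
\sum_{\chi\ne1}\exp[-n^{-0.9}\|\chi\|/8]=n^{-\omega(1)}.
\end{equation}
By Fourier inversion, given the labelling, $\sigma(Q_i')$ takes each value with probability $(1\pm\delta_i)/|\Sigma|$, where
\[
\delta_i=\sum_{\chi\ne1}\prod_{e\in Q_i}\frac{|1+\chi(e)|}2.
\]
Expose the $Q_i'$ in decreasing order of $i$. We see that the conditioned law of the labelling has density proportional to a function lying between $1-\sum\delta_i$ and $\prod(1+\delta_i)$.

If $\chi(e)\ne1$ then $|1+\chi(e)|/2\le7/8$. So for any characters $\chi_1,\dots,\chi_k$, independence of the labels gives
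\[
\E\prod_i\prod_{e\in Q_i}\frac{|1+\chi_i(e)|}2\le\prod_i\exp[-n^{-0.9}\|\chi_i\|/8].
\]
Summing and using \eqref{chars}, we get $\E\prod(1+\delta_i)=1+n^{-\omega(1)}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{ThmA} and \ref{ThmB}]
The same estimate shows that the class of $G_{n,p}$ is within $o(1)$ of uniform in total variation. So w.h.p.\ $\odd(G_{n,p})\sim n/2$, and \eqref{parity} gives the lower bound in Theorem~\ref{ThmA}.

For $d\le40\ell$ apply Theorem~\ref{ThmC}, with its $\eps$ small in terms of the present one. In the range of Theorem~\ref{ThmA} we have $\E W=o(n)$, and in that of Theorem~\ref{ThmB} we have $\E W=o(1)$. Both theorems follow in this case. Note also that for $10\ell\le d\le40\ell$ (and small $\eps$), Theorem~\ref{ThmC} says that w.v.h.p.\ $G^*_{n,p}$ is decomposable.

For $d>40\ell$, choose an integer $k\le\sqrt n$ with $10\ell\le d/k^2\le40\ell$. Give the pairs independent colours from $\{0,\dots,k\}$, with each nonzero colour having probability $p/k$. Let $G_i$ be the graph of colour $i$, and $G=G_1+\dots+G_k$. Condition on $G_2,\dots,G_k$ being divisible and, for Theorem~\ref{ThmB}, on $G_1$ being divisible too. We claim that, up to $n^{-\omega(1)}$ in total variation:
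\begin{itemize}
\item[(i)] $G_i$ has the law of $G^*_{n,p/k}$ if it is conditioned, and of $G_{n,p/k}$ if not;
\item[(ii)] $G$ has the law of $G_{n,p}$ for Theorem~\ref{ThmA}, and of $G^*_{n,p}$ for Theorem~\ref{ThmB}.
\end{itemize}

For (i), generate the colouring in two stages. In the first, most pairs receive their colours, but for each $i\ge1$ a set $Q_i$ of density $n^{-0.9}$ is left undecided. In the second, a uniform subset $Q_i'$ of $Q_i$ receives colour $i$ and the rest of $Q_i$ receives colour $0$. By Lemma~\ref{Lcoin}, the conditioning has almost no effect on the first stage. Given the first stage, the conditions on the other graphs have no effect on $G_i$.

For (ii), do the same, but give $Q_i-Q_i'$ colour $i-1$. The condition on $G_i$ prescribes $\sigma(Q_i')$ in terms of the first stage and $Q_{i+1}'$, so Lemma~\ref{Lcoin} again applies. The graph $G$ depends only on the first stage and $Q_1'$. The conditions on $G_2,\dots,G_k$ do not involve $Q_1'$, and given these, $G_1$ is divisible if and only if $G$ is. This proves (ii).

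By (i) and a union bound, w.h.p.\ all the conditioned $G_i$ are decomposable. With (ii) this gives Theorem~\ref{ThmB}. For Theorem~\ref{ThmA}, it gives $\lv(G)\le\lv(G_1)$, and w.h.p.\ $\lv(G_1)\le(1/4+o(1))n$ by (i) and the case already proved.
\end{proof}

\section{Appendix: generics}\label{App}

\begin{proof}[Proof of Lemma~\ref{Lgen}]
(a) Property (G1) follows from the Chernoff bound if $K$ is large. The expected number of violations of (G2) is at most
\[
\sum_sn\,(enp/s)^s(sp)^{3s/2+K}=n\sum_s(ed\sqrt{sp})^s(sp)^K.
\]
Here $ed\sqrt{sp}=O(1/\ell)$. So the terms with $s>\ell$ total $n^{-\omega(1)}$, and the others total $O(n^{-20})$ for large $K$.

For (G3), a \emph{chain} is the union of a sequence of at most four triangles in which consecutive ones share an edge. An edge near both $v$ and $x$ lies in a chain containing $v$ and $x$. A chain on $s\le6$ vertices has at least $2s-3$ edges. So the expected number of chains containing two vertices of a given $X$ is at most $\mu=O(pd^4|X|^2)$. The probability that there are $i$ edge-disjoint such chains is at most $\mu^i/i!$, which is at most $n^{-30|X|}$ for $i\ge e^2\mu+30|X|\ell$. We may thus assume that this happens for no $X$. By (G1) each edge lies in $O(d^4)$ chains, so $\nu(X)=O(d^4)(\mu+|X|\ell)$, and (G3) follows.

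(b) First suppose that no pairs are excluded. Split $X$ into halves of size $s$ (ignoring one vertex if necessary), and let $y=\lceil se^{-\sqrt\ell}\rceil$. If there is no matching of size $s-y$ between the halves, K\"onig's theorem gives sets on opposite sides, of sizes $i$ and $s+y-i\ge i$, with no edges between them. Here $i\ge y$, and the probability is at most
\[
\sum_{i\ge y}2(es/y)^{2i}e^{-pis/2}=n^{-\omega(1)},
\]
since $ps=\Omega(\ell)$. In general, choose the excluded pairs as well. With probability $1-n^{-\omega(1)}$ the number chosen is a negligible multiple of $|X|$, and we delete them from the matching.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lnibble}]
Assume (G1) and \eqref{nbhd}. Given $N_S(u)$, each $v\in N_S(u)$ has degree $(1\pm\ell^{-1/4})d$ in $S[N_S(u)]$ with probability $1-\exp[-\Omega(\sqrt\ell)]$. By \eqref{BD2} applied inside each neighbourhood, w.v.h.p.\ all but $n^{3/2}\exp[-\ell^{1/3}]$ edges of $S$ lie in $(1\pm\ell^{-1/4})d$ triangles. Call the others \emph{exceptional}. Edges will stay exceptional once they become so.

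Suppose $H\sub S$, and each non-exceptional edge of $H$ lies in $(1\pm\gamma)x$ triangles of $H$, where $x\ge\ell^{0.9}$ and $\gamma\le1/2$. A \emph{bite} of size $s\le2\tau$ activates each triangle of $H$ independently with probability $s/x$. Active triangles that share no edge with another active triangle are \emph{accepted}, and the edges of the other active triangles are \emph{wasted}. Let $H^*$ be the set of edges in no active triangle.

Declare exceptional every edge that shares a triangle with an exceptional edge. Any other edge $e\in H$ lies in $H^*$ with probability at most $e^{-s/2}$, and is wasted with probability $O(s^2)$. Each cherry on $e$ survives with probability $(1-s/x)^{2(1\pm\gamma)x-1}$. By \eqref{BD2}, with $c=2$ and $\mu=O(x)$, the number of cherries on $e$ in $H^*$ is
\[
(1\pm\gamma^*)xe^{-2s},\qquad\gamma^*=(1+O(s))\gamma+\ell^{-1/4},
\]
with probability $1-\exp[-\Omega(\ell^{0.4})]$. Declare $e$ exceptional if this fails.

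Let $\Delta$ be the maximum degree of the non-exceptional part of $H$. By \eqref{BD2}, with $c=O(d)$, the following hold with probability $1-n^{-\omega(1)}$.
\begin{itemize}
\item The number of exceptional edges is multiplied by at most $O(d)$, and then grows by at most $n^{3/2}\exp[-\ell^{1/3}]$.
\item The non-exceptional part of $H^*$ has maximum degree at most $e^{-s/2}\Delta+n^{1/3}$.
\item The non-exceptional wasted edges have maximum degree $O(s^2\Delta)+n^{1/3}$.
\end{itemize}

Realize the removal process by giving each triangle of $S$ an exponential clock of mean $d$, and deleting the triangle when its clock rings if it is still present. The triangles that ring by time $2\tau$ constitute a bite of size $(1+o(1))2\tau$, with $H=S$ and $x=d$. The graph $S(2\tau)$ consists of $H^*$ and some wasted edges, and the non-exceptional ones among the latter have maximum degree $O(\tau^2np)$.

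Starting from this $H^*$, take $\lceil2s^{-1}\log(1/s)\rceil$ further bites of size $s=\tau^2$, and form a packing from the triangles they accept. There are $(\log\ell)^{O(1)}$ bites, and throughout them $x\ge d(\log\ell)^{-O(1)}$ and $\gamma\le\ell^{-1/4}(\log\ell)^{O(1)}$. The number of exceptional edges stays below $n^{3/2}\exp[-\ell^{1/4}]$. Among the non-exceptional edges, those wasted in these bites have maximum degree $O(s^2\cdot np/s)$, and those remaining at the end have maximum degree $O(s\,np)$. Both bounds are $O(\tau^2np)$.
\end{proof}

\end{document}
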